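\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\n}{\noindent}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\vp}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{klem}[thm]{Key Lemma}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rk}{Remark}
\theoremstyle{definition}
\newtheorem*{note}{Notation}

\begin{document}

\title{When Does the Chain of Multiplier Spaces Stop?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a discrete group and $H=\ell_2$. The space $M_d(G;H)$ consists of the functions $f\colon G\to B(H)$ that can be factorized as
$$f(t_1t_2\ldots t_d)=\xi_1(t_1)\xi_2(t_2)\ldots\xi_d(t_d)$$
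with bounded operator valued factors. Pisier proved that on a free group these spaces are all different, already for scalar functions. We show that on \emph{every} non-amenable group the only constraint on their norms is monotonicity: each non-decreasing positive sequence is the sequence of the $M_d$-norms of some operator valued function. The argument is short, and it contains a new proof of the recent theorem that unitarizable discrete groups are amenable. For scalar functions we prove that $G$ is amenable iff
$$M_2(G)=M_3(G).$$
This strengthens Bo\.zejko's criterion for amenability, as well as Haagerup's theorem on the Herz--Schur multipliers of free groups. Both characterizations extend to cancellative semigroups, among which they single out the amenable groups. The scalar case with $d\ge3$ is left open.
\end{abstract}

{\bf Plan}

\S 0. Introduction

\S 1. Thin sets of edges

\S 2. The $B(H)$-valued case

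\S 3. The scalar case: $M_2(G)$ and $M_3(G)$

\S 4. Cancellative semigroups

\setcounter{section}{-1}

\section{Introduction}\label{sec0}

Day \cite{Da} and Dixmier \cite{Di} proved in 1950 that an amenable group is unitarizable: each of its uniformly bounded (u.b.) representations on a Hilbert space is similar to a unitary one. Dixmier asked about the converse. Pisier \cite{P1,P2,P4} turned this into a question about a decreasing chain of function spaces, which we now recall.

\begin{note}
Let $G$ be a discrete semigroup with unit $e$, let $H$ be a Hilbert space and let $d\ge1$. For $f\colon G\to B(H)$ we set
$$\|f\|_{M_d}=\inf\prod_{k=1}^d\ \sup_{t\in G}\|\xi_k(t)\|\ \in[0,\infty].$$
The infimum is over all Hilbert spaces $H_k$ with $H_0=H_d=H$ and all functions $\xi_k\colon G\to B(H_k,H_{k-1})$ such that
\begin{equation}\label{eq0.1}
\forall\, t_1,\ldots,t_d\in G\qquad f(t_1\ldots t_d)=\xi_1(t_1)\ldots\xi_d(t_d).
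\end{equation}
The functions of finite norm form a Banach space $M_d(G;H)$. For $c\ge1$, let $B_c(G;H)$ be the space of the functions $t\mapsto\xi\pi(t)\eta$, where $\pi$ is a unital representation with $\sup_t\|\pi(t)\|\le c$ and $\xi,\eta$ are bounded operators. We write $B(G;H)=B_1(G;H)$ and $UB(G;H)=\bigcup_cB_c(G;H)$, and we omit $H$ when $H=\bb C$.
\end{note}

Since $G$ has a unit, $\|f\|_{M_d}$ is non-decreasing in $d$, and
$$B(G;H)\subset UB(G;H)\subset\cdots\subset M_3(G;H)\subset M_2(G;H)\subset M_1(G;H).$$
When $G$ is a group, $M_2(G)$ is the space of Herz--Schur multipliers. If the group is amenable, the chain stops at $d=2$. More generally, we have the following.

\begin{thm}[Pisier, {\cite[Theorem 4.4]{P4}}]\label{thm0.1}
Let $H=\ell_2$. If $B_\theta(G;H)=B_c(G;H)$ for some $1\le\theta<c$, then $M_d(G;H)=M_{d+1}(G;H)$ for some $d$. In particular, this holds if every u.b.\ representation of $G$ is similar to a contractive one.
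\end{thm}

This leads to a question that is stronger than Dixmier's.

\medskip
\n{\bf Question.} If two consecutive terms of the chain coincide, must $G$ be an amenable group?
\medskip

The earlier results on discrete groups are of two kinds. Those of the first kind hold for all non-amenable groups, but they compare a space of multipliers only with $B$, the smallest space of the chain. Thus Bo\.zejko \cite{Bo} proved that $M_2(G)=B(G)$ forces amenability. In September 2026, OpenAI \cite{O} solved Dixmier's problem for discrete groups (see also Alekseev's account \cite{A}, and \cite{MO} for the earlier case of Burnside groups). It follows from that solution that $M_d(G;\ell_2)\ne B(G;\ell_2)$ for all $d$ when $G$ is not amenable.

The results of the second kind distinguish the spaces of the chain from one another, but they use a free group. Haagerup showed that $M_2(\bb F_\infty)\ne UB(\bb F_\infty)$ (see \cite[Remark 3.2]{P4}). The main theorem of \cite{P4} is that $M_d(\bb F_\infty)\ne M_{d+1}(\bb F_\infty)$ for all $d$, and its proof follows the cancellations in a product of reduced words.

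Our first result answers the Question in the operator valued case, in the strongest possible form.

\begin{thm}\label{thm0.2}
Let $G$ be a non-amenable discrete group and let $0<a_1\le a_2\le\cdots\le\infty$, with $a_1<\infty$. Then there is a function $f\colon G\to B(\ell_2)$ such that
$$\forall\, d\ge1\qquad \|f\|_{M_d}=a_d.$$
In particular, $M_d(G;\ell_2)\ne M_{d+1}(G;\ell_2)$ for every $d\ge1$.
\end{thm}

The second result concerns scalar functions.

\begin{thm}\label{thm0.3}
A discrete group $G$ is amenable iff $M_2(G)=M_3(G)$.
\end{thm}

Since $B(G)\subset UB(G)\subset M_3(G)$, this contains Bo\.zejko's theorem, and it extends Haagerup's to all non-amenable discrete groups.

Theorem \ref{thm0.1} is stated for semigroups, and so covers power bounded operators ($G=\bb N$), for which the similarity problem goes back to Foguel's counterexample \cite{F}. Combining the two preceding theorems with known results on $\bb N$, we settle the cancellative case.

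\begin{thm}\label{thm0.4}
The following properties of a (two-sided) cancellative semigroup $G$ with unit are equivalent.
\begin{itemize}
\item[\rm(i)] $G$ is an amenable group.
\item[\rm(ii)] Every u.b.\ representation of $G$ is similar to a contractive one.
\item[\rm(iii)] $M_d(G;\ell_2)=M_{d+1}(G;\ell_2)$ for some $d\ge1$.
\item[\rm(iv)] $M_2(G)=M_3(G)$.
\end{itemize}
\end{thm}

\begin{rem}\label{rem0.5}
Two problems are \emph{not} solved here. We do not know whether the scalar spaces $M_d(G)$ and $M_{d+1}(G)$ differ for every non-amenable $G$ when $d\ge3$. We also prove nothing about Dixmier's problem for non-discrete locally compact groups.
\end{rem}

Several of our ingredients are borrowed. The splitting of a Cayley graph into two thin parts (Lemma \ref{lem1.2}) belongs to the theory of Littlewood functions, see \cite{W,BoF,GGMT}. The idea of matching such a splitting with a random finite dimensional object that behaves well on all small sets of indices comes from \cite{O}, where it serves to build a non-inner bounded cocycle. Kernels of the form $U_{i_0i_1}U_{i_1i_2}\ldots$, with $U$ unitary, appear in a lemma due to Junge \cite[Lemma 5.5]{P4}, and our lower bounds follow its proof. Theorem \ref{thm0.3} also uses the operator amplification theorem of Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}.

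The main new step is the upper bound in Key Lemma \ref{lem2.1}. It replaces the analysis of reduced words by a sum of $d$ terms, each of which has one small factor.

The paper is organized as follows. In \S\ref{sec1} we prove two elementary lemmas. Theorems \ref{thm0.2}, \ref{thm0.3} and \ref{thm0.4} are then proved in \S\ref{sec2}, \S\ref{sec3} and \S\ref{sec4} respectively.

\section{Thin sets of edges}\label{sec1}

In \S\S\ref{sec1}--\ref{sec3}, $G$ is a discrete group and $\lambda$ is its left regular representation. By a \emph{list} we mean a finite sequence $s_1,\ldots,s_n$ in $G$, with repetitions allowed. To a list we associate the number
$$R=\Big\|\sum_{i=1}^n\lambda(s_i)\Big\|.$$
The matrix coefficients of this operator count repetitions, so no element occurs more than $R$ times in the list. In particular, $1\le R\le n$.

By Kesten's criterion \cite{K}, a non-amenable group has a list with $R<n$. The $n^\ell$ products of $\ell$ of its terms form a new list, whose associated number is at most $R^\ell$. Therefore
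\begin{equation}\label{eq1.1}
\text{if $G$ is not amenable, then $R/n$ can be made arbitrarily small.}
\end{equation}

Fix a list, and let $E=G\times\{1,\ldots,n\}$. We view $(x,i)\in E$ as an edge with \emph{origin} $x$ and \emph{end} $xs_i$. The group acts on $E$ by $t(x,i)=(tx,i)$.

\begin{defn}\label{defn1.1}
A set $A\subset E$ is \emph{thin at the ends} if each element of $G$ is the end of at most $R$ edges of $A$. A set $B\subset E$ is \emph{thin at the origins} if each element of $G$ is the origin of at most $R$ edges of $B$.
\end{defn}

Both properties are preserved by the action of $G$.

\begin{lem}\label{lem1.2}
There is a partition $E=A\cup B$ with $A$ thin at the ends and $B$ thin at the origins.
\end{lem}

\begin{proof}
Consider the bipartite multigraph on $G\times\{0,1\}$ in which the edge $(x,i)$ joins $(x,0)$ to $(xs_i,1)$. Its adjacency operator $T$ has norm $R$, because the left and right regular representations are unitarily equivalent. Choose $R'$ with $R<R'<\lfloor R\rfloor+1$. In each connected component, pick a vertex $v$ and put
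$$h=\sum_{k\ge0}(T/R')^k\delta_v$$
on that component. This defines a strictly positive function $h$ on the vertices, with $Th\le R'h$ pointwise.

Let $B$ be the set of the edges $(x,i)$ such that $h(xs_i,1)\ge h(x,0)$, and let $A=E\setminus B$. If $x$ is the origin of $p$ edges of $B$, then
$$p\,h(x,0)\le (Th)(x,0)\le R'h(x,0).$$
Since $p$ is an integer, $p\le R$. Likewise, if $y$ is the end of $p$ edges of $A$, then $p\,h(y,1)\le(Th)(y,1)\le R'h(y,1)$, so that $p\le R$.
\end{proof}

The next lemma is a standard net argument, included for completeness.

\begin{lem}\label{lem1.3}
Let $1\le R\le n$. There is a real orthogonal $n\times n$ matrix $U$ such that every submatrix of $U$ with at most $R$ rows and at most $R$ columns has norm at most
\begin{equation}\label{eq1.2}
\gamma=5\Big(\frac Rn\,\log\frac{25\,n}{R}\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $r=\lfloor R\rfloor$, and let $U$ be Haar distributed on the orthogonal group. For unit vectors $u,v\in\bb R^n$, the usual bound for spherical caps \cite[Lemma 2.2]{Ba} gives
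$$\bb P\{|\langle Uu,v\rangle|>\tau\}\le2\exp(-n\tau^2/2).$$
In the unit sphere of each $r$-dimensional coordinate subspace, fix a $\frac14$-net with at most $9^r$ points. Altogether these nets have at most $\binom nr9^r\le(25n/r)^r$ points. Take $\tau^2=5(r/n)\log(25n/r)$. The probability that $|\langle Uu,v\rangle|>\tau$ for some pair of net points is at most $2(25n/r)^{-r/2}<1$. So there is a $U$ for which this happens for no pair.

The norm of a matrix is at most twice the maximum modulus of its bilinear form on a pair of $\frac14$-nets. Hence all $r\times r$ submatrices of this $U$ have norm at most $2\tau$. Finally $2\tau\le\gamma$, since $x\mapsto x\log(25/x)$ is increasing on $(0,1]$.
\end{proof}

\section{The $B(H)$-valued case}\label{sec2}

Fix a list $s_1,\ldots,s_n$, a matrix $U$ as in Lemma \ref{lem1.3}, and an integer $d\ge1$. Let $(e_{ij})$ be the matrix units of $B(\bb C^n)$. We define a finitely supported function $f\colon G\to B(\bb C^n)$ by
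\begin{equation}\label{eq2.1}
f(t)=\sum_{s_{i_0}s_{i_1}\ldots s_{i_d}=t}U_{i_0i_1}U_{i_1i_2}\ldots U_{i_{d-1}i_d}\ e_{i_0i_d}.
\end{equation}
The products $s_{i_0}\ldots s_{i_d}$ need not be distinct.

\begin{klem}\label{lem2.1}
With $\gamma$ as in \eqref{eq1.2}, we have
$$\|f\|_{M_d}\le d\gamma\qquad\text{and}\qquad \|f\|_{M_m}=1\quad\text{for all } m\ge d+1.$$
\end{klem}

\begin{proof}
We first write $f$ as a coefficient of a unitary representation. Let $\pi$ be the permutation representation of $G$ on $\ell_2(E)$, and define $V\in B(\ell_2(E))$ by
$$V\delta_{(y,j)}=\sum_{i=1}^nU_{ij}\,\delta_{(ys_i^{-1},\,i)}.$$
For each $y$, the operator $V$ maps the span of the edges with origin $y$ onto the span of the edges with end $y$, and its matrix between these two spaces is $U$. Thus $V$ is unitary. It clearly commutes with $\pi$.

Let $(e_i)$ be the canonical basis of $\bb C^n$, and define isometries $J,K\colon\bb C^n\to\ell_2(E)$ by
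$$Je_i=\delta_{(e,i)},\qquad Ke_j=\delta_{(s_j^{-1},\,j)}.$$
The entry of $V$ in row $(x,i)$ and column $(y,j)$ equals $U_{ij}$ if $y=xs_i$, and vanishes otherwise. Hence $f(t)_{ij}$ is the entry of $V^d$ in row $(e,i)$ and column $(ts_j^{-1},j)$. In other words,
\begin{equation}\label{eq2.2}
f(t)=J^*V^d\pi(t)K.
\end{equation}
In particular, $\|f\|_{M_m}\le1$ for every $m$. Moreover, the rows of $V^d$ are unit vectors and $(t,j)\mapsto(ts_j^{-1},j)$ is a bijection of $E$, so
\begin{equation}\label{eq2.3}
\sum_{t\in G}\ \sum_{i,j}f(t)_{ij}^2=n.
\end{equation}

\medskip
\n{\it The lower bound.} Consider any factorization $f(t_0\ldots t_d)=\xi_0(t_0)\ldots\xi_d(t_d)$ with $d+1$ bounded factors. Let $D_k=\sum_i\xi_k(s_i)\otimes e_{ii}$, so that $\|D_k\|\le\sup_t\|\xi_k(t)\|$. Then
\begin{align*}
D_0(1\otimes U)D_1\ldots(1\otimes U)D_d
&=\sum_{i_0,\ldots,i_d}f(s_{i_0}\ldots s_{i_d})\otimes U_{i_0i_1}\ldots U_{i_{d-1}i_d}\,e_{i_0i_d}\\
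&=\sum_{t\in G}f(t)\otimes f(t).
\end{align*}
By \eqref{eq2.3}, the quadratic form of the last operator takes the value $1$ at the unit vector $n^{-1/2}\sum_ie_i\otimes e_i$. Hence $\prod_k\sup_t\|\xi_k(t)\|\ge1$. This gives $\|f\|_{M_{d+1}}\ge1$, and therefore $\|f\|_{M_m}=1$ for all $m\ge d+1$.

\medskip
\n{\it The upper bound.} For $F\subset E$, let $P_F$ be the orthogonal projection onto $\ell_2(F)$. Suppose that $A'$ is thin at the ends and $B'$ is thin at the origins. Then $P_{A'}VP_{B'}$ is a direct sum, over $y\in G$, of submatrices of $U$ with at most $R$ rows and at most $R$ columns. So its norm is at most $\gamma$. Now $\pi(t)P_{B'}=P_{tB'}\pi(t)$, and $tB'$ is again thin at the origins. Hence
\begin{equation}\label{eq2.4}
\sup_{t\in G}\|P_{A'}V\pi(t)P_{B'}\|\le\gamma.
\end{equation}

Let $E=A\cup B$ be the partition from Lemma \ref{lem1.2}, and let
$$A_0=\{(e,i)\mid 1\le i\le n\},\qquad B_0=\{(s_j^{-1},j)\mid 1\le j\le n\}.$$
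No element occurs more than $R$ times in the list, so $A_0$ is thin at the ends and $B_0$ is thin at the origins. Also $J^*=J^*P_{A_0}$ and $K=P_{B_0}K$. Put
$$P_0=P_{A_0},\qquad Q_d=P_{B_0},\qquad P_k=P_A,\quad Q_k=P_B\quad(1\le k\le d-1).$$
Given $t_1,\ldots,t_d\in G$, write $X_k=V\pi(t_k)$. Since $V$ commutes with $\pi$, \eqref{eq2.2} yields
$$f(t_1\ldots t_d)=J^*P_0\,X_1X_2\ldots X_d\,Q_dK.$$
For $1\le k\le d-1$, we insert $1=P_k+Q_k$ between $X_k$ and $X_{k+1}$. We expand, and group the terms according to the first index $k\le d$ at which $Q_k$ appears. The result is
\begin{multline}\label{eq2.5}
f(t_1\ldots t_d)=\sum_{k=1}^d J^*\,(P_0X_1)\ldots(P_{k-2}X_{k-1})\\
\times(P_{k-1}X_kQ_k)\,X_{k+1}\ldots X_d\,K,
\end{multline}
where empty products are omitted.

After absorbing $J^*$ and $K$ into the first and last factors, each summand is a product of $d$ contractions, the $l$-th of which depends only on $t_l$. By \eqref{eq2.4}, the $k$-th factor of the $k$-th summand has norm at most $\gamma$. Rescaling, we can write the $k$-th summand as $\gamma\,\xi_1^k(t_1)\ldots\xi_d^k(t_d)$, with all the $\xi_l^k$ contractive. If $d=1$, we are done. If $d\ge2$, let $\xi_1$ be the row $(\xi_1^k)_k$, let $\xi_d$ be the column $(\xi_d^k)_k$, and let $\xi_l=\bigoplus_k\xi_l^k$ for $1<l<d$. Then
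$$f(t_1\ldots t_d)=\gamma\,\xi_1(t_1)\ldots\xi_d(t_d).$$
The row and the column have norm at most $\sqrt d$, and the other factors are contractive. Thus $\|f\|_{M_d}\le d\gamma$.
\end{proof}

\begin{rk}
The individual summands in \eqref{eq2.5} need not be functions of the product $t_1\ldots t_d$. Only their sum is. This is why the partition $E=A\cup B$ needs no invariance property.
\end{rk}

\begin{proof}[Proof of Theorem \ref{thm0.2}]
For a uniformly bounded family $(f_\alpha)$ of operator valued functions, we have
\begin{equation}\label{eq2.6}
\Big\|\bigoplus_\alpha f_\alpha\Big\|_{M_m}=\sup_\alpha\|f_\alpha\|_{M_m}.
\end{equation}
Indeed, one inequality follows by compression. For the other, take direct sums of factorizations in which all the factors but the first are contractive.

Let $d\ge1$, and let $b$ be a rational number with $0<b<a_{d+1}$. By \eqref{eq1.1}, the number $\gamma$ can be made arbitrarily small. So Key Lemma \ref{lem2.1} provides, after multiplication by $b$, a matrix valued function $f_{d,b}$ such that
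$$\|f_{d,b}\|_{M_m}\le a_1\quad(m\le d),\qquad\quad\|f_{d,b}\|_{M_m}=b\quad(m\ge d+1).$$
All these functions are bounded by $a_1$. Let $f$ be the direct sum of the constant scalar function $a_1$ and of the countably many $f_{d,b}$. Its values act on a space that we identify with $\ell_2$.

Fix $m$. Since the sequence $(a_d)$ is non-decreasing, every summand has $M_m$-norm at most $a_m$. If $m=1$, the constant summand has norm $a_1$. If $m\ge2$, the norms of the summands $f_{m-1,b}$ have supremum $a_m$. By \eqref{eq2.6}, $\|f\|_{M_m}=a_m$.

For the last assertion, take $a_m=1$ for $m\le d$ and $a_m=\infty$ for $m>d$.
\end{proof}

\begin{rem}\label{rem2.2}
Theorems \ref{thm0.1} and \ref{thm0.2} together show that a non-amenable discrete group is not unitarizable, which is the theorem of \cite{O}. They also show that the spaces $B_c(G;\ell_2)$ are pairwise distinct. Moreover, a function in $B_c(G;\ell_2)$ has $\|f\|_{M_d}=O(c^d)$, so the choice $a_d=d!$ gives
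$$UB(G;\ell_2)\ne\bigcap_{d\ge1}M_d(G;\ell_2).$$
\end{rem}

\section{The scalar case: $M_2(G)$ and $M_3(G)$}\label{sec3}

The function \eqref{eq2.1} does not settle the scalar problem. Passing from $n\times n$ matrices to their entries costs a factor that is larger than the gain $1/\gamma$. For $d=2$ we get around this by using lists for which $R$ is nearly as small as $\sqrt n$.

We begin with a form of the classical estimate behind Bo\.zejko's theorem (compare \cite[\S2]{P4}).

\begin{lem}\label{lem3.1}
If $f\colon G\to\bb C$ is supported on the elements of a list with associated number $R$, then $\|f\|_{M_2}\le2R^{1/2}\|f\|_\infty$.
\end{lem}

\begin{proof}
For each pair $(x,y)$ with $f(x^{-1}y)\ne0$, select one edge with origin $x$ and end $y$. This edge lies in one of the sets $A$, $B$ of Lemma \ref{lem1.2}, and we split accordingly
$$f(x^{-1}y)=\alpha(x,y)+\beta(x,y).$$
Each column of $\alpha$ and each row of $\beta$ has at most $R$ non-zero entries, hence has $\ell_2$-norm at most $R^{1/2}\|f\|_\infty$. With the bilinear pairing on $\ell_2(G)$, we have
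$$f(t_1t_2)=\langle\delta_{t_1^{-1}},\alpha(\cdot,t_2)\rangle+\langle\beta(t_1^{-1},\cdot),\delta_{t_2}\rangle.$$
Adding these two factorizations as in the proof of Key Lemma \ref{lem2.1} gives the result.
\end{proof}

\begin{pro}\label{pro3.2}
For every list $s_1,\ldots,s_n$ there is a finitely supported function $f\colon G\to\bb C$ such that
$$\|f\|_{M_2}\le2R^{3/2}\qquad\text{and}\qquad\|f\|_{M_3}\ge\frac{n^4}{4R^6}.$$
\end{pro}

\begin{proof}
Let $m(t)$ be the number of triples $(i,j,k)$ with $s_is_js_k=t$. The operator $\sum_tm(t)\lambda(t)$ is the cube of $\sum_i\lambda(s_i)$, so its norm is at most $R^3$. Applying it to $\delta_e$ gives $\sum_tm(t)^2\le R^6$. Put
$$L=2R^6/n^3,\qquad \Omega=\{t\in G\mid m(t)\le L\}.$$
Then $\sum_{t\notin\Omega}m(t)\le R^6/L=n^3/2$. Since $\sum_tm(t)=n^3$, we get $\sum_{t\in\Omega}m(t)\ge n^3/2$.

Let $F$ be the unitary Fourier matrix of order $n$, so that $|F_{ij}|=n^{-1/2}$. Given three sequences of signs $(\vp_i),(\vp'_j),(\vp''_k)$, we set
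$$x(t)=\frac1n\sum_{s_is_js_k=t}\vp_i\vp'_j\vp''_k\,F_{ij}F_{jk}.$$
We always have $|x(t)|\le m(t)/n^2$. If the $3n$ signs are independent and uniform, the products $\vp_i\vp'_j\vp''_k$ are orthonormal, so $\bb E|x(t)|^2=m(t)/n^4$. We can therefore fix the signs so that $\sum_{t\in\Omega}|x(t)|^2\ge1/(2n)$. Then
\begin{equation}\label{eq3.1}
\sum_{t\in G}|x(t)|\ge\frac{n^2}L\sum_{t\in\Omega}|x(t)|^2\ge\frac n{2L}=\frac{n^4}{4R^6}.
\end{equation}

Let $f(t)=\overline{x(t)}/|x(t)|$ when $x(t)\ne0$, and $f(t)=0$ otherwise. Lemma \ref{lem3.1}, applied to the list of the $n^3$ products $s_is_js_k$, gives $\|f\|_{M_2}\le2R^{3/2}$.

Now consider any factorization $f(t_1t_2t_3)=\xi_1(t_1)\xi_2(t_2)\xi_3(t_3)$. Let $D_1$ be the row $(\vp_i\xi_1(s_i))_i$, let $D_2$ be the diagonal matrix with entries $\vp'_j\xi_2(s_j)$, and let $D_3$ be the column $(\vp''_k\xi_3(s_k))_k$. We have $\|D_2\|\le\sup_t\|\xi_2(t)\|$, and $\|D_l\|\le\sqrt n\,\sup_t\|\xi_l(t)\|$ for $l=1,3$. Hence
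$$\sum_t|x(t)|=\sum_tx(t)f(t)=\frac1n\,D_1(1\otimes F)D_2(1\otimes F)D_3\le\prod_{l=1}^3\sup_t\|\xi_l(t)\|.$$
Together with \eqref{eq3.1}, this is the announced lower bound.
\end{proof}

The ratio of the two norms in Proposition \ref{pro3.2} is at least $n^4/(8R^{15/2})$. We therefore need long lists with $R=o(n^{8/15})$, which is much more than \eqref{eq1.1} provides. They are supplied by the operator amplification theorem of \cite{JMRW}, which extends a scalar construction due to Ta-Shma \cite{T}.

\begin{thm}[Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}]\label{thm3.3}
Let $I$ be a finite set, and let $0<\delta_0<1$ and $\eta>0$. There is a constant $C$ with the following property. For each $0<\delta<1$ there are an integer $\ell$ and a non-empty multiset $W$ of elements of $I^\ell$, with $|W|\le C\delta^{-2-\eta}$, such that every family $(T_i)_{i\in I}$ of contractive square matrices, of any common size, satisfies
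$$\Big\|\frac1{|I|}\sum_{i\in I}T_i\Big\|\le\delta_0\quad\Longrightarrow\quad
\Big\|\frac1{|W|}\sum_{w\in W}T_{w_\ell}\ldots T_{w_1}\Big\|\le\delta.$$
\end{thm}

Since $W$ does not depend on the size of the matrices, the same implication holds for contractions on any Hilbert space. Indeed, we can apply it to the compressions $PT_iP$ and let the finite rank projection $P$ tend strongly to the identity.

\begin{proof}[Proof of Theorem \ref{thm0.3}]
If $G$ is amenable, then $M_2(G)=B(G)$ (see \cite[Theorem 2.3]{P4}), and hence $M_2(G)=M_3(G)$.

Assume that $G$ is not amenable. Choose a finite family $(g_i)_{i\in I}$ in $G$ and $\delta_0<1$ with $\|\sum_i\lambda(g_i)\|\le\delta_0|I|$. We apply Theorem \ref{thm3.3} with $T_i=\lambda(g_i)$ and $\eta=1/10$. The products $g_{w_\ell}\ldots g_{w_1}$, for $w\in W$, form a list with
$$n\le C\delta^{-21/10}\qquad\text{and}\qquad R\le\delta n.$$
Eliminating $\delta$, we find $R\le C^{10/21}n^{11/21}$. Moreover $n\ge1/\delta$, because $R\ge1$. So $n\to\infty$ when $\delta\to0$.

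Since $11/21<8/15$, Proposition \ref{pro3.2} shows that $\|f\|_{M_3}/\|f\|_{M_2}$ is unbounded on the non-zero finitely supported functions. By the open mapping theorem, the contractive inclusion $M_3(G)\subset M_2(G)$ is not onto.
\end{proof}

\section{Cancellative semigroups}\label{sec4}

Let $G$ be a cancellative semigroup with unit that is not a group, and fix a non-invertible $s\in G$. If $st=e$, then $sts=s$, so $ts=e$ and $s$ would be invertible. Thus $e\notin sG$. In particular the powers $s^m$ $(m\ge0)$ are distinct.

We will reduce the study of $G$ to that of $\bb N=\{0,1,2,\ldots\}$ by a variant of induction of representations.

\begin{lem}\label{lem4.1}
Given $\varphi\colon\bb N\to B(H)$, define $\tilde\varphi\colon G\to B(H)$ by $\tilde\varphi(s^m)=\varphi(m)$, and $\tilde\varphi(t)=0$ if $t$ is not a power of $s$. Then
$$\forall\, d\ge1\qquad\|\tilde\varphi\|_{M_d(G;H)}=\|\varphi\|_{M_d(\bb N;H)}.$$
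\end{lem}

\begin{proof}
The inequality $\ge$ follows by restriction. For the converse, let $Z=G\setminus sG$, so that $e\in Z$, and let $G_\infty=\bigcap_ks^kG$. By left cancellation, the elements of $G\setminus G_\infty$ are exactly those of the form $s^bz$ with $b\in\bb N$ and $z\in Z$, and this expression is unique. Note also that $G_\infty G\subset G_\infty$ and $sG_\infty\subset G_\infty$.

Suppose that $\varphi(m_1+\cdots+m_d)=\eta_1(m_1)\ldots\eta_d(m_d)$, with each $\eta_k$ bounded. For $t\in G$, we define a $Z\times Z$ matrix $\xi_k(t)$ with operator entries by
$$\xi_k(t)_{z,z'}=\begin{cases}\eta_k(b)&\text{if } zt=s^bz'\text{ for some } b\in\bb N,\\ 0&\text{otherwise.}\end{cases}$$
By uniqueness, each row has at most one non-zero entry. The same is true of each column. Indeed, suppose that $zt=s^bz'$ and $\tilde zt=s^{\tilde b}z'$ with $\tilde b\ge b$. Right cancellation gives $\tilde z=s^{\tilde b-b}z$, and since $\tilde z\in Z$ this forces $\tilde z=z$. Consequently $\|\xi_k(t)\|\le\sup_m\|\eta_k(m)\|$.

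We claim that the $(e,e)$ entry of $\xi_1(t_1)\ldots\xi_d(t_d)$ is $\tilde\varphi(t_1\ldots t_d)$. This entry vanishes unless there are $z_0,\ldots,z_d\in Z$ and $b_1,\ldots,b_d\in\bb N$ with
$$z_0=z_d=e\qquad\text{and}\qquad z_{k-1}t_k=s^{b_k}z_k\quad(1\le k\le d).$$
If such data exist, they are unique. In that case $t_1\ldots t_d=s^{b_1+\cdots+b_d}$, and the entry equals $\eta_1(b_1)\ldots\eta_d(b_d)=\tilde\varphi(t_1\ldots t_d)$.

Conversely, suppose that $t_1\ldots t_d$ is a power of $s$. Then no product $t_1\ldots t_k$ lies in $G_\infty$. Starting from $z_0=e$, we can therefore define $b_k$ and $z_k$ successively by $z_{k-1}t_k=s^{b_k}z_k$, and we have $t_1\ldots t_k=s^{b_1+\cdots+b_k}z_k$. By uniqueness, $z_d=e$. This proves the claim.

Keeping only row $e$ of $\xi_1$ and column $e$ of $\xi_d$, we obtain a factorization \eqref{eq0.1} of $\tilde\varphi$ with the required bounds.
\end{proof}

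We use two known facts about $\bb N$, both recorded in this form at the end of \cite[\S5]{P4}. The first is due to Pisier \cite{P3} and the second follows from the work of Kalton and Le Merdy \cite{KLM}:
\begin{equation}\label{eq4.1}
M_2(\bb N)\ne M_3(\bb N),\qquad\quad M_d(\bb N;\ell_2)\ne M_{d+1}(\bb N;\ell_2)\quad(d\ge1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm0.4}]
The implication (i) $\Rightarrow$ (ii) is the Day--Dixmier theorem, (ii) $\Rightarrow$ (iii) is Theorem \ref{thm0.1}, and (i) $\Rightarrow$ (iv) is the easy half of Theorem \ref{thm0.3}.

It remains to show that (iii) and (iv) both fail when (i) fails. If $G$ is a non-amenable group, this is the content of Theorems \ref{thm0.2} and \ref{thm0.3}. If $G$ is not a group, it follows from \eqref{eq4.1} and Lemma \ref{lem4.1}.
\end{proof}

\end{document}
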